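\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\GL}{\mathrm{GL}_2(\Z)}
\newcommand{\Per}{\operatorname{Per}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\title{The Classification of Lorenz Attractors up to Homeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A transitive overlapping dynamical system, or expanding Lorenz map, determines a geometric Lorenz attractor. Williams proved in 1979 that a homeomorphism close to the identity between two such attractors preserves the critical itineraries. We classify the attractors under arbitrary homeomorphisms. (1) Two of them are homeomorphic if and only if their flows are topologically equivalent, and if and only if their critical itineraries are related by an explicit partial action of $\GL$. (2) If the homeomorphism extends to $\R^3$, then the critical itineraries are equal, up to exchange of the two symbols. Thus the entropy of the interval map is an invariant of the embedded attractor but not of the abstract one, even in the symmetric case.
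\end{abstract}

\section{Introduction}

The Lorenz attractor is among the best known objects in dynamics. Its geometric model is due to Afraimovich, Bykov and Shilnikov \cite{ABS} and to Guckenheimer and Williams \cite{GW,W}, and Tucker \cite{T} proved that the Lorenz equations have an attractor of this kind. The model is built from a map of an interval $J=[l,r]$ of the form
\[
T(x)=\begin{cases} g_0(x) & \text{if } l\le x<q,\\ g_1(x) & \text{if } q<x\le r,\end{cases}
\]
where $g_0$ and $g_1$ are continuous and increasing on $J_0=[l,q]$ and $J_1=[q,r]$, respectively, and
\begin{enumerate}
\item $g_0(q)=r$ and $g_1(q)=l$,
\item $l<g_0(l)$ and $g_1(r)<r$,
\item for some $s>1$, both branches multiply distances by at least $s$.
\end{enumerate}
These are the {\bf overlapping systems} of Barnsley, Harding and Vince \cite{BHV}, restricted to the invariant interval $[g_1(q),g_0(q)]$. We leave $T$ undefined at $q$. Call $T$ {\bf transitive} if the forward images of every nonempty open interval cover $(l,r)$. This holds under the classical hypothesis $s>\sqrt2$ (Lemma~\ref{lemLeo}).

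The itinerary of a point records the branches used by its orbit. The {\bf critical itineraries} $\alpha$ and $\beta$ are the limits of the itinerary of $x$ as $x\uparrow q$ and as $x\downarrow q$. They determine $T$ up to conjugacy by an increasing homeomorphism (\cite{HS}, \cite[Theorem 5.4]{BHV}), and we identify systems that are conjugate in this way. The entropy of $T$ is $-\ln x$, where $x$ is the least positive zero of $\sum(\beta_n-\alpha_n)x^n$ \cite{BHV}.

The critical itineraries therefore settle the homeomorphism problem on the interval. This paper concerns the same problem for the Lorenz attractor $\Lambda(T)$. Williams \cite{W} showed that a homeomorphism close to the identity preserves $(\alpha,\beta)$, and that each homeomorphism type arises from at most countably many pairs. For the role of $(\alpha,\beta)$ as moduli of the flow see \cite{GW,Rand}, and for another invariant that distinguishes uncountably many attractors see \cite{K}. To our knowledge, it has not been determined which pairs give the same space.

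The answer is given by three moves. Write
\begin{equation}\label{eqBlocks}
\alpha=0\;10^{k_1}\,10^{k_2}\,10^{k_3}\cdots,\qquad \beta=10^{j_1}\,10^{j_2}\,10^{j_3}\cdots,
\end{equation}
with exponents $k_n,j_n\ge0$, and let $m$ be an integer.
\begin{itemize}
\item The {\bf exchange} interchanges $\alpha$ with $\beta$ and the symbol $0$ with $1$.
\item The {\bf twist} replaces every pair $(k_n,j_n)$ by $(k_n+m,\;j_n+m)$.
\item The {\bf reflection} replaces every pair $(k_n,j_n)$ by $(m-j_n,\;m-k_n)$.
\end{itemize}
A twist or reflection is {\bf allowed} if the new exponents are nonnegative and the new $\alpha$ is not $0111\cdots$. The exchange is always allowed. Our main result, Theorem~\ref{thmMain}, is that two Lorenz attractors are homeomorphic if and only if their critical itineraries are connected by finitely many allowed moves, and that the flows are then topologically equivalent. So the topology of a Lorenz attractor determines its dynamics, although it does not determine the interval map.

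The moves generate a partial action of $\GL$, which transforms the rotation interval of $T$ projectively. When both endpoints of that interval are irrational, its class modulo $\GL$ is a complete invariant (Theorem~\ref{thmRot}). For the symmetric maps of constant slope one may ask whether the attractor determines the slope. This is the analogue of the Ingram conjecture for tent maps, proved in \cite{BBS}. The analogue holds with countably many exceptions, and exceptions do occur (Theorem~\ref{thmSym}). Finally, Theorem~\ref{thmAmbient} shows that a homeomorphism of $\R^3$ carrying one attractor onto another preserves $(\alpha,\beta)$ up to the exchange, with no assumption that it is near the identity.

Several ideas are borrowed. The branched surface, the book structure at the equilibrium, and the use of periodic orbits as conjugacy classes in a free group are due to Williams \cite{W}. Changing the cross-section of a flow, under the control of a cone of homology directions, follows Parry and Sullivan \cite{PS} and Fried \cite{Fr}. The closest precedent for the form of the answer is the classification of Denjoy continua by $\GL$ \cite{Fo,BaW}.

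Section~\ref{secPer} treats periodic orbits and the cone that they span. The attractor is defined in Section~\ref{secAtt}. Section~\ref{secMoves} shows that the moves preserve the attractor and assembles them into the action of $\GL$. Section~\ref{secHomeo} extracts a matrix from an arbitrary homeomorphism. The classification and its consequences are in Section~\ref{secClass}, and embedded attractors are treated in Section~\ref{secSpace}.

\section{Periodic Words and the Rotation Cone}\label{secPer}

By conditions 2 and 3, the functions $g_0(x)-x$ and $x-g_1(x)$ have a positive lower bound. Hence runs of equal symbols in itineraries have bounded length. Expansion gives $g_0(l)<g_1(r)$, so $T$ maps $J\setminus\{q\}$ onto $(l,r)$.

\begin{lemma}[Williams]\label{lemLeo}
If $s>\sqrt2$, then $T$ is transitive.
\end{lemma}

\begin{proof}
Given an open interval $I_0$, let $I_{n+1}$ be the image of a longest component of $I_n\setminus\{q\}$. Then $|I_{n+2}|\ge (s^2/2)|I_n|$ unless $q\in I_n\cap I_{n+1}$. So this exception occurs for some $n$, and then $I_{n+1}$ contains $(l,q]$ or $[q,r)$, say the former. A point of $(q,r)$ has a preimage in $(l,q)$, or else a preimage in $(q,r)$ that is larger by a definite amount. Hence it lies in a forward image of $(l,q)$.
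\end{proof}

From now on $T$ is transitive. A periodic orbit, which by our convention avoids $q$, spells a cyclic word in $0$ and $1$. Let $\Per(T)$ be the set of these {\bf periodic words}. By expansion, different orbits spell different words, and no periodic word is a proper power. For a word $w$, let $|w|_i$ be the number of occurrences of $i$, and let $[w]$ be the column vector with entries $|w|_0,|w|_1$.

\begin{definition}
The {\bf rotation cone} $C(T)\subset\R^2$ is the closed convex cone generated by the vectors $[w]$, $w\in\Per(T)$.
\end{definition}

For a periodic point $p$, fix an open interval $V_p\ni p$ so small that all its pullbacks along the orbit of $p$ are defined and lie, together with $V_p$, in $(l,r)\setminus\{q\}$. We say that a word $a$ of length $n$ {\it leads} from $x$ to $y$ if $T^nx=y$ and $a$ lists the branches used.

\begin{lemma}\label{lemPer}
Let $T$ be a transitive overlapping system.
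\begin{enumerate}
\item Periodic points are dense in $J$.
\item For each $u\in\Per(T)$, the direction of $[u]$ is the limit of the directions of $[w_n]$ for some sequence of distinct $w_n\in\Per(T)$.
\item $C(T)$ has nonempty interior, and $C(T)\setminus\{0\}$ lies in the open positive quadrant.
\item Any cofinite subset of $\Per(T)$ generates $C(T)$ and determines $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find one periodic point. Choose $n$ with $s^n\ge6$. Divide $J$ into closed intervals of a common length $\delta$, so small that each contains at most one point where $T^n$ is undefined. Each contains a closed interval of length $\delta/3$ on which $T^n$ is defined, and whose image therefore contains an interval of the division. A cycle of such coverings gives a periodic point.

Now let $p$ be any periodic point, with word $u$. Suppose that a word $c$ leads from $x\in V_p$ to $p$. Pulling back along $c$ and then along $u^k$ maps a small closed neighborhood of $p$ into itself when $k$ is large. This gives a periodic point whose itinerary repeats $u^kc$. As $k\to\infty$ its orbit comes arbitrarily close to each point of the orbit segment from $x$ to $p$. By transitivity, any open interval contains a point $y\in(l,r)$, not on the orbit of $p$, that is eventually mapped to $p$, and $y$ lies on the orbit of some $x\in V_p$. Statements 1 and 2 follow.

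The cone lies in the open quadrant because runs are bounded. Suppose that a linear functional $\lambda$ vanishes on it. For $y\in(l,r)$, choose a word $a$ leading from a point of $V_p$ to $y$, and put $f(y)=\lambda[a]$. The same word leads from $V_p$ to every point near $y$. If $b$ leads from such a point to $p$, then the periodic itineraries repeating $u^kab$ show that $\lambda[a]=-\lambda[b]$. Thus $f$ is well defined and locally constant, hence constant. Since $f(Ty)=f(y)+\lambda[i]$ for $y$ in the interior of $J_i$, we get $\lambda=0$. This proves statement 3.

Statement 4 follows from statements 1 and 2, because $\alpha$ is the lexicographic supremum of the periodic itineraries that begin with $0$, and $\beta$ is the infimum of those that begin with $1$, even after finitely many are discarded.
\end{proof}

\section{An Overlapping System and its Lorenz Attractor}\label{secAtt}

Take two disjoint rectangles $J_0\times[-1,1]$ and $J_1\times[-1,1]$, with coordinates $(x,z)$. Glue them along $x=q$, $z\le0$. Their lower sides then form the {\it branch line} $J\times\{-1\}$. Glue each point $(x,1)$ of the $i$th rectangle to $(g_i(x),-1)$. The resulting finite complex $L$ carries the semiflow
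\[
\dot x=0,\qquad \dot z=|z|+|x-q|,
\]
whose only fixed point is $(q,0)$. Collapsing $J\times[-1,0]$ shows that $L$ is homotopy equivalent to a figure eight. Its fundamental group is the free group $F$ on the letters $0$ and $1$, which stand for passages through the two rectangles.

\begin{definition}[Williams]
The {\bf Lorenz attractor} $\Lambda(T)$ is the space of all full orbits $\gamma:\R\to L$ of the semiflow, with the topology of uniform convergence on compact sets. Its flow $\phi_t$ is translation of time, and $O$ is its fixed point. The projection $\pi:\Lambda(T)\to L$ is $\pi(\gamma)=\gamma(0)$.
\end{definition}

Two flows are {\it topologically equivalent} if a homeomorphism carries orbits onto orbits and preserves their direction. We need a way to recognize equivalent flows from return maps.

Let $\phi$ be a flow on a compact metric space $\Lambda$ with a fixed point $O$. A {\it cross-section} is a compact set $\Sigma\subset\Lambda\setminus\{O\}$ that meets every orbit except $O$, and such that $(t,p)\mapsto\phi_tp$ maps some $(-\varepsilon,\varepsilon)\times\Sigma$ homeomorphically onto an open set. The time since the last visit to $\Sigma$ and the time until the next visit are continuous functions into $(0,\infty]$, both on $\Sigma$ and on $\Lambda\setminus\Sigma$. Indeed, compactness of $\Sigma$ gives lower semicontinuity and the openness condition gives upper semicontinuity. In particular, the first return map $P$ and its inverse are continuous, with open domains.

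\begin{definition}
Let $I$ be a compact interval, $D\subset I$ a finite set, and $R$ a continuous map of $I\setminus D$ onto the interior of $I$. A {\bf history} is a sequence $x_0,x_1,\dots$ with $R(x_{n+1})=x_n$ that is infinite or ends at an endpoint of $I$. A flow {\bf lies over} $R$ if there are a cross-section $\Sigma$ and a continuous map $\xi:\Sigma\to I$ such that
\[
p\longmapsto \big(\xi(p),\ \xi(P^{-1}p),\ \xi(P^{-2}p),\dots\big)
\]
is a bijection from $\Sigma$ onto the set of histories. The sequence continues for as long as $P^{-1}$ is defined.
\end{definition}

By construction $\Lambda(T)$ lies over $T$. Here $\Sigma$ is the preimage of the branch line under $\pi$, and $\xi$ is the coordinate $x$. The finite histories belong to the two orbits that leave $O$.

\begin{lemma}\label{lemUnique}
Two flows that lie over the same map are topologically equivalent.
\end{lemma}

\begin{proof}
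Let $h:\Sigma\to\Sigma'$ be the bijection that preserves histories. It conjugates the return maps. If $p_k\to p$ and $h(p_k)\to p'$, then continuity of the inverse return maps shows, term by term, that $p$ and $p'$ have the same history. By compactness $h$ is a homeomorphism.

For $p\notin\Sigma\cup\{O\}$, let $a$ and $b$ be the times since the last visit and until the next visit to $\Sigma$. At least one is finite. Put $\theta(p)=1/b-1/a$. This is a continuous function, and an increasing coordinate on each orbit segment outside $\Sigma$. Its range is $\R$ on a segment between two visits, $(-\infty,0)$ after a last visit, and $(0,\infty)$ before a first visit. The map $h$ matches the segments of the two flows, type by type. Extend it to the bijection that preserves $\theta$ on each segment.

On the open subset of $\Lambda\setminus\Sigma$ where $a<\infty$, the extension is $p\mapsto\phi'_t(p')$, where $p'=h(\phi_{-a}p)$ and $t$ is determined by
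\[
\frac1{\tau'-t}-\frac1t=\theta(p),\qquad 0<t<\tau'.
\]
Here $\tau'\in(0,\infty]$ is the return time of $p'$. The solution depends continuously on $p$, and it tends to $0$ as $a\to0$. The same holds with time reversed where $b<\infty$. The extension, and likewise its inverse, is therefore continuous away from the fixed points. It extends to them because $\Lambda$ is the one-point compactification of $\Lambda\setminus\{O\}$.
\end{proof}

The attractor of a geometric Lorenz flow in $\R^3$ also lies over its interval map, because its return map contracts the fibers over the interval \cite{GW,W}. It is therefore topologically equivalent to $\Lambda(T)$.

\section{The Three Moves}\label{secMoves}

Normalize the coordinate so that $q=0$ and $r=1$. Define $\psi:J\to\R$ by $\psi(x)=x$ on $[0,1]$ and $\psi(x)=\psi(g_0(x))-1$ for $x<0$. This function is continuous and increasing, and it does not decrease distances. So $G=\psi\circ g_1:[0,1]\to\R$ is continuous, increasing and expanding, with $G(1)<1$. Moreover $\psi$ conjugates $T$ to
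\[
T_G(x)=\begin{cases}x+1&\text{if } G(0)\le x<0,\\ G(x)&\text{if } 0<x\le1.\end{cases}
\]
Conversely, let $G$ be any such function. Then $G(0)<0$, and $T_G$ becomes an overlapping system when each interval $[-k,-k+1]$ is rescaled by the factor $c^{-k}$, with $c>1$ close to $1$.

For any continuous, increasing, expanding $G:[0,1]\to\R$, and for $G(x)\notin\Z$, put
\[
k_G(x)=-\lfloor G(x)\rfloor,\qquad R_G(x)=G(x)+k_G(x)\in(0,1).
\]
If $G(1)<1$, then $R_G$ gives the first return of $T_G$ to $(0,1]$, and the word read during that return is $10^{k_G(x)}$.

\begin{lemma}\label{lemReturn}
Suppose that $G(1)<1$.
\begin{enumerate}
\item $T_G$ is transitive if and only if the forward $R_G$-images of every nonempty open interval cover $(0,1)$.
\item $\Lambda(T_G)$ lies over $R_G$.
\end{enumerate}
\end{lemma}

\begin{proof}
The condition in statement 1 is clearly necessary. It is sufficient for two reasons. Every open interval has an image that contains an open subinterval of $(0,1)$. Also, since $G(1)-G(0)>1$, every $y\in(G(0),0]$ equals $G(x)+j$ for some $x\in(0,1)$ and some integer $j\ge0$.

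For statement 2 use $\Sigma_1=\pi^{-1}(J_1\times\{1/2\})$, with the coordinate $x\in J_1=[0,1]$. The orbit that leaves $O$ through the rectangle over $J_1$ first meets $\Sigma_1$ at $x=0$. The other orbit that leaves $O$ arrives at the branch line at $r$, and first meets $\Sigma_1$ at $x=1$. Every other nonconstant orbit has an infinite history, so it meets $\Sigma_1$ infinitely often in the past, because runs of $0$ are bounded. Thus $\Sigma_1$ is a cross-section. The orbit of a point of $\Sigma_1$ with coordinate $x$ tends to $O$ without returning if $G(x)\in\Z$, and otherwise returns with coordinate $R_G(x)$. The path in $L$ between two visits is determined by $x$. Hence the points of $\Sigma_1$ correspond bijectively to the histories of $R_G$.
\end{proof}

The two orbits that leave $O$ play symmetric roles on $\Sigma_1$. This symmetry is the source of the reflection.

By Nielsen's theorem \cite{N}, abelianization is an isomorphism from the outer automorphism group of $F$ onto $\GL$. So each $A\in\GL$ defines a permutation $\Phi_A$ of the conjugacy classes of $F$, and $\Phi_{AB}=\Phi_A\Phi_B$. We regard cyclic words as conjugacy classes. To the exchange, twist and reflection we assign the matrices
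\[
E=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\begin{pmatrix}1&m\\0&1\end{pmatrix},\qquad
\begin{pmatrix}-1&m\\0&1\end{pmatrix}.
\]
The last two come from the automorphisms $0\mapsto0^{\pm1}$, $1\mapsto10^m$, which send the block $10^k$ to $10^{m\pm k}$.

\begin{definition}
A matrix $A\in\GL$ is {\bf admissible} for $T$ if it maps $C(T)\setminus\{0\}$ into the open positive quadrant.
\end{definition}

\begin{lemma}\label{lemMove}
A move is allowed for $T$ if and only if its matrix $A$ is admissible. In that case it produces the critical itineraries of a transitive overlapping system $T'$ such that $\Per(T')=\Phi_A\Per(T)$, and $\Lambda(T')$ is topologically equivalent to $\Lambda(T)$.
\end{lemma}

\begin{proof}
For the exchange, take $T'(x)=-T(-x)$. For the other moves write $T=T_G$, and put
\[
G'(x)=G(x)-m\quad\text{(twist)},\qquad G'(x)=1-m-G(1-x)\quad\text{(reflection)}.
\]
In the first case $R_{G'}=R_G$ and $k_{G'}=k_G+m$. In the second, $x\mapsto1-x$ conjugates $R_G$ to $R_{G'}$, and $k_{G'}(1-x)=m-k_G(x)$. The exponents $k_n$ and $j_n$ in (\ref{eqBlocks}) are the limits of $k_G(R_G^{n-1}x)$ as $x\uparrow1$ and $x\downarrow0$, respectively. The corresponding limits for $G'$ are therefore the exponents prescribed by the move.

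Suppose that $G'(1)<1$, and let $T'=T_{G'}$. Its critical itineraries are the prescribed ones, so the move is allowed. Periodic orbits of $T_G$ correspond to those of $R_G$, so $\Per(T')=\Phi_A\Per(T)$. By Lemmas~\ref{lemReturn} and~\ref{lemUnique}, $T'$ is transitive and the flows are equivalent. Finally $A\,C(T)=C(T')$, so $A$ is admissible.

Suppose that $G'(1)\ge1$. If $G'(1)>1$, the first exponent of the new $\alpha$ is negative. If $G'(1)=1$, all its exponents are zero. So the move is not allowed. Assume that $A$ is nevertheless admissible. Then the averages of $k_{G'}$ over the periodic orbits of $R_{G'}$ have a positive lower bound, and in particular $G'(0)<0$. If $G'(1)>1$, then $G'$ has a fixed point in $(0,1)$, where $k_{G'}=0$, a contradiction. If $G'(1)=1$, let $f$ be the inverse of $G'$. Then $f^n\to1$ uniformly on $[0,1]$. For large $n$ the map $x\mapsto f(f^n(x)-1)$ sends $[0,1]$ into $(0,f(0)]\subset(0,1)$, so it has a fixed point there. This point is periodic under $R_{G'}$, and the average of $k_{G'}$ over its orbit is $1/(n+1)$, again a contradiction.
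\end{proof}

\begin{theorem}\label{thmAction}
If $A$ is admissible for $T$, then there is a unique transitive overlapping system $A\cdot T$ with $\Per(A\cdot T)=\Phi_A\Per(T)$. It is obtained from $T$ by finitely many allowed moves whose matrices have product $A$, and $C(A\cdot T)=A\,C(T)$.
\end{theorem}

\begin{proof}
Uniqueness follows from Lemma~\ref{lemPer}. Let $K$ be the convex cone of row vectors that are positive on $C(T)\setminus\{0\}$. The admissible matrices are those whose rows form a basis of $\Z^2$ contained in $K$.

Any two primitive vectors $v,w\in K$ are joined by a chain in $K$ whose consecutive terms form bases. Indeed, if $|\det(v,w)|>1$, then by Pick's formula the triangle $0,v,w$ contains a primitive vector $e$ other than $v$ and $w$. This vector lies in $K$, and both $|\det(v,e)|$ and $|\det(e,w)|$ are smaller than $|\det(v,w)|$. Induction gives the chain.

Two bases with the same second row differ by left multiplication by the matrix of a twist or a reflection, and $E$ interchanges the rows. Following a chain from $(0\ \,1)$ to the second row of $A$, we obtain $A=A_n\cdots A_1$, where each $A_i$ is the matrix of a move and each $A_i\cdots A_1$ is admissible for $T$. Now apply Lemma~\ref{lemMove} $n$ times.
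\end{proof}

\section{Homeomorphisms and Periodic Words}\label{secHomeo}

In this section $\Sigma$ is the cross-section over the branch line. Let $W\subset\Lambda(T)$ consist of $O$ and the two orbits that leave it. The set $W$ may be dense. The points of $\Sigma\setminus W$ are those with infinite history, and the {\it symbolic past} of such a point is the sequence of branches used by its history. We shall use the following observation twice.

\medskip\noindent
$(*)$ \ If $P^{-n}$ is defined all along a path in $\Sigma$, then the first $n$ symbols of the past are constant along that path.
\medskip

\noindent Indeed, for $1\le j\le n$ the function $\xi\circ P^{-j}$ is continuous on the path and omits the value $q$.

For a periodic point $p$ of $T$, let $\sigma_p\subset\Sigma$ consist of the histories obtained by pulling back points of $V_p$ along the orbit of $p$. It is an arc, mapped homeomorphically onto $V_p$ by $\xi$. Let $Z_p$ be the union of the orbits through $\sigma_p$. This set is path connected and contains the closed orbit over $p$. By transitivity, every $y\in(l,r)$ is the coordinate of a point of $Z_p\cap\Sigma$.

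\begin{definition}
Let $Y$ be a triod, that is, three arcs joined at a common endpoint $o$. A {\bf book point} of a space is the image of $(o,0)$ under an embedding of $Y\times(-1,1)$.
\end{definition}

\begin{lemma}\label{lemBook}
Every point of $W$ is a book point of $\Lambda(T)$. No point of any $Z_p$ is a book point.
\end{lemma}

\begin{proof}
Choose periodic points $p_1,p_2,p_3$ on different orbits. For each $j$, some word leads from $V_{p_j}$ to $q$, and hence to every point near $q$. This gives three arcs in $\Sigma$ lying homeomorphically over a closed neighborhood $N$ of $q$. They are disjoint because their symbolic pasts differ. The set $\Delta=\{(x,z)\in L: x\in N,\ z\le1/2\}$ is a disc. Its boundary contains the arc $e$ formed by the two copies of $\{q\}\times[0,1/2]$. Lift $\Delta$ to $\Lambda(T)$ by following each point backward to the branch line and continuing with the past supplied by the $j$th arc. Points of $e$ never reach the branch line in backward time, and need no choice. The lift is continuous, since the time needed to reach the branch line tends to infinity near $e$. The three lifted discs meet exactly along the lift of $e$. So $O$ is a book point, and so are some points on each orbit that leaves it. The flow preserves book points, which proves the first statement.

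For the second, it suffices to consider a point of $\sigma_p$. Take a path in $\xi^{-1}(V_p)$ starting at that point. By $(*)$ and induction on $n$, the map $P^{-n}$ is defined along the path, and $\xi\circ P^{-n}$ takes values in the $n$th pullback of $V_p$, which lies in $(l,r)$. Hence the path stays in $\sigma_p$. Every sufficiently small path connected subset of $\Lambda(T)$ containing the point therefore lies in $\{\phi_t\sigma_p:|t|<\varepsilon\}$, which is homeomorphic to an open subset of the plane. By invariance of domain, no neighborhood of $(o,0)$ in $Y\times(-1,1)$ embeds in the plane.
\end{proof}

In the universal cover of $L$, label the lifts of the branch line by the elements of $F$, so that a passage through rectangle $i$ leads from $g$ to $gi$. The {\it ends} of $F$ are the infinite reduced words. The stabilizer of an end is trivial or infinite cyclic, and an element $g\ne1$ fixes exactly the two ends $g^{\pm\infty}=\lim_{n\to\infty} g^{\pm n}$. Call a word {\it positive} if it uses only the letters $0,1$, and {\it negative} if it uses only their inverses.

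A lift of an orbit $\gamma\in\Lambda(T)\setminus W$ converges in backward time to an end, its {\bf backward end}. This end equals $g\nu$, where $g$ labels the last branch line crossed up to time $0$, and $\nu$ is the infinite negative word given by the symbolic past.

\begin{lemma}\label{lemEnd}
Consider a path in $\Lambda(T)\setminus W$, and lift its projection to the universal cover of $L$.
\begin{enumerate}
\item The backward end $\eta$ is constant along the path.
\item If the path is a loop whose class $g\in F$ is nontrivial and not a proper power, then $g$ fixes $\eta$ and is conjugate to $w^{\pm1}$, where $w$ is a periodic word of $T$, or the period of $\alpha$ or $\beta$.
\item If the path is defined on $[0,\infty)$ and its lift converges to an eventually negative end, then that end is $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally the path can be pushed along the flow into $\Sigma\setminus W$. Statement 1 then follows from $(*)$.

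In statement 2 we get $g\eta=\eta$, so $\eta=g^{\pm\infty}$. Since $\eta$ is eventually negative, $g$ is conjugate to $w^{\pm1}$ for a positive word $w$ that eventually repeats in the symbolic past. Thus a history contains points $x_1,x_2,\dots$ such that $w$ leads from $x_{n+1}$ to $x_n$. The branches are increasing, so $x_n$ converges monotonically to a point $y$. If the orbit of $y$ avoids $q$, then its itinerary is $www\cdots$, and $w\in\Per(T)$. Otherwise $T^jx_n$ tends to $q$ from one side for some $j$, and a shift of $www\cdots$ equals $\alpha$ or $\beta$.

For statement 3, let $g_t$ label the last branch line crossed by the orbit at parameter $t$ of the path. Then $\eta=g_t\nu_t$ with $\nu_t$ negative. Only a positive suffix of $g_t$ can cancel in this product. So the reduced word $g_t$ is a prefix of $\eta$ followed by a positive word. A limit of such words is $\eta$ or is eventually positive.
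\end{proof}

Let $\gamma_u$ denote the closed orbit with periodic word $u$, regarded as an oriented loop.

\begin{prop}\label{propMatrix}
Let $H:\Lambda(T)\to\Lambda(T')$ be a homeomorphism. There is an $A\in\GL$ such that the loop $\pi'H\gamma_u$ has class $\Phi_A(u)$ for every $u\in\Per(T)$. This matrix is admissible for $T$, and $T'=A\cdot T$.
\end{prop}

\begin{proof}
The space $\Lambda(T)$ is the inverse limit of copies of $L$ under the time-one map of the semiflow, which is homotopic to the identity. For a finite complex $X$, the set $[\,\cdot\,,X]$ of homotopy classes of maps into $X$ turns inverse limits of compact metric spaces into direct limits \cite[Chapter I, \S5]{MS}. Hence composition with $\pi$ is a bijection $[L,X]\to[\Lambda(T),X]$, and likewise for $\pi'$. Choose $h:L\to L'$ and $h':L'\to L$ with $h\pi\simeq\pi'H$ and $h'\pi'\simeq\pi H^{-1}$. Then $h'h\pi\simeq\pi$, so $h'h$ is homotopic to the identity, and so is $hh'$. Thus $h$ induces an outer automorphism $\Phi_A$ of $F$, and the first assertion holds.

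Let $u\in\Per(T)$. By Lemma~\ref{lemBook}, every set $H(Z_p)$ is disjoint from $W'$. In particular $H\gamma_u$ avoids $W'$. Its class $\Phi_A(u)$ is nontrivial and not a proper power. By Lemma~\ref{lemEnd} it equals $w^{\pm1}$, where $w$ belongs to $\Per(T')$ or is the period of $\alpha'$ or $\beta'$.

We claim that the sign is positive. Choose a periodic point $p$ with word $v\ne u$, and a point of $Z_p\cap\Sigma$ whose coordinate lies on the periodic orbit with word $u$. Its forward orbit $\delta$ is asymptotic to $\gamma_u$. By uniform continuity, the ray $H\delta$ is asymptotic to the loop $H\gamma_u$ traversed repeatedly. A lift of $\pi'H\delta$ therefore converges to $g^{\infty}$, where $g$ represents $\Phi_A(u)$. If the sign were negative, this end would be eventually negative, and so it would be the backward end of $H\delta$. But $H\delta$ is joined to $H\gamma_v$ by a path in $H(Z_p)$, so this backward end is also fixed by a representative of $\Phi_A(v)$. Its stabilizer is cyclic, and neither class is a proper power. Hence $u$ would be conjugate to $v^{\pm1}$, which is false.

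It follows that $\Phi_A(u)\in\Per(T')$ with at most two exceptions. The same applies to $H^{-1}$, so $\Phi_A\Per(T)$ and $\Per(T')$ differ by a finite set. By statement 4 of Lemma~\ref{lemPer}, $A\,C(T)=C(T')$, and so $A$ is admissible. The same statement, with Theorem~\ref{thmAction}, gives $T'=A\cdot T$.
\end{proof}

\section{Classification of Lorenz Attractors}\label{secClass}

\begin{theorem}\label{thmMain}
For transitive overlapping systems $T$ and $T'$, the following statements are equivalent.
\begin{enumerate}
\item The spaces $\Lambda(T)$ and $\Lambda(T')$ are homeomorphic.
\item $\Per(T')=\Phi_A\Per(T)$ for some $A\in\GL$.
\item The critical itineraries of $T'$ are obtained from those of $T$ by finitely many allowed exchanges, twists and reflections.
\item The flows on $\Lambda(T)$ and $\Lambda(T')$ are topologically equivalent.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1\Rightarrow2)$ is Proposition~\ref{propMatrix}. $(2\Rightarrow3)$ follows from Theorem~\ref{thmAction}, since $A\,C(T)=C(T')$ makes $A$ admissible. $(3\Rightarrow4)$ is Lemma~\ref{lemMove}, and $(4\Rightarrow1)$ is trivial.
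\end{proof}

Twists with $m>0$ are always allowed, so every Lorenz attractor arises from infinitely many overlapping systems. Coincidences also occur within the classical range of slopes. Let
\[
U_s(x)=sx-\operatorname{sign}(x),\qquad x\in[-1,1],\quad \sqrt2<s<2,
\]
be the symmetric uniform system. Its entropy is $\ln s$ \cite{P}.

\begin{example}
Let $s\approx1.513$ be the positive root of $s^4-s^3-s^2+s-1$. Then $U_s$ has $\alpha=\overline{01101}$ and $\beta=\overline{10010}$, where a bar denotes repetition. The exponents are $k=\overline{0,1,1}$ and $j=\overline{2,1}$. The reflection with $m=2$ gives
\[
\alpha'=\overline{011},\qquad\beta'=\overline{1001010}.
\]
The entropy equation for this pair reduces to $1-x-x^2+x^5-x^6+x^9=0$, whose least positive root has $1/x\approx1.553$. By Parry's theorem \cite{P}, the new system is conjugate to a uniform one with this slope. So two uniform systems with different slopes, both greater than $\sqrt2$, have the same Lorenz attractor.
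\end{example}

For the next two theorems we recall the rotation theory of \cite{M,ALMT}. Glue $l$ to $r$. Replacing $g_0$ by $\max(g_0,g_1(r))$ turns $T$ into a continuous monotone circle map $T_+$. Replacing instead $g_1$ by $\min(g_1,g_0(l))$ gives another, $T_-$. Let $\rho_\pm$ be their rotation numbers. The frequency of $1$ in any periodic word lies in the {\it rotation interval} $[\rho_-,\rho_+]$. Every rational number in $(\rho_-,\rho_+)$ is such a frequency, with at most two exceptions that come from orbits through $q$. Thus $C(T)$ is the cone over the vectors $(1-\rho,\rho)$ with $\rho\in[\rho_-,\rho_+]$.

\begin{theorem}\label{thmRot}
If $\Lambda(T)$ and $\Lambda(T')$ are homeomorphic, then $C(T')=A\,C(T)$ for some $A\in\GL$. The converse holds if both endpoints of the rotation interval of $T$ are irrational.
\end{theorem}

\begin{proof}
The first statement follows from Theorem~\ref{thmMain}. If $\rho_+$ is irrational, then $T_+$ has no periodic point, so the orbit of $r$ never returns to the closed arc on which $T_+$ is constant. It is therefore also the orbit of $r$ under $T$, and the first $n\ge1$ symbols of its itinerary contain exactly $1+\lfloor n\rho_+\rfloor$ ones. So $\rho_+$ determines $\alpha$. Likewise an irrational $\rho_-$ determines $\beta$. Now if $C(T')=A\,C(T)$, then $A$ is admissible, and $T'$ and $A\cdot T$ have the same rotation interval, with irrational endpoints. Hence $T'=A\cdot T$.
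\end{proof}

\begin{theorem}\label{thmSym}
Let $s,t\in(\sqrt2,2)$.
\begin{enumerate}
\item If $s\ne t$ and $\Lambda(U_s)$ is homeomorphic to $\Lambda(U_t)$, then the endpoints of the rotation interval of $U_s$ are quadratic irrationals. Only countably many $s$ have this property.
\item There are $s\ne t$ for which $\Lambda(U_s)$ and $\Lambda(U_t)$ are homeomorphic.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $U_t=A\cdot U_s$. Both cones are invariant under $E$, so $B=A^{-1}EAE$ maps $C(U_s)$ onto itself. Its determinant is $1$, so it preserves each of the two boundary rays. If $B$ is the identity $I$, then $A$ commutes with $E$, so $A=\pm I$ or $\pm E$. Admissibility leaves only $I$ and $E$, whence $U_t=U_s$ and $s=t$. So $B\neq I$. Its eigenvalues are then positive and different from $1$, and its eigendirections, which are the boundary rays, are quadratic irrational. By the proof of Theorem~\ref{thmRot}, they determine $s$.

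The number $\rho_+(U_s)$ is a continuous function on $[\sqrt2,2]$. It equals $1$ at $s=2$. It equals $1/2$ at $s=\sqrt2$, where $\pm(\sqrt2-1)$ is a cycle of the upper circle map. By symmetry $\rho_-=1-\rho_+$. Hence every closed convex $E$-invariant cone with interior in the open quadrant, whose boundary rays also lie in that quadrant, is $C(U_s)$ for some $s$. Take the two different cones defined in the quadrant by $Q_1\ge0$ and $Q_2\ge0$, where
\[
Q_1=11xy-2x^2-2y^2,\qquad Q_2=19xy-8x^2-8y^2.
\]
Both forms have discriminant $105$, so the boundary rays are irrational. The matrix
\[
A=\begin{pmatrix}-2&11\\-1&6\end{pmatrix}\in\GL
\]
satisfies $Q_2\circ A=Q_1$ and sends $(1,1)$ to $(9,5)$. It therefore maps the first cone onto the second, and Theorem~\ref{thmRot} applies.
\end{proof}

\section{Lorenz Attractors in Space}\label{secSpace}

For distinct $u,v\in\Per(T)$, let $N_T(u,v)$ be the number of pairs $(x,y)$, with $x$ on the orbit of $u$ and $y$ on the orbit of $v$, whose order is reversed by $T$. In the geometric Lorenz model the closed orbits form a closed braid whose crossings all have the same sign and correspond to such pairs \cite{BiW}. Their linking numbers therefore satisfy
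\begin{equation}\label{eqLink}
2\,|\operatorname{lk}(\gamma_u,\gamma_v)|=N_T(u,v).
\end{equation}
Call an embedding of $\Lambda(T)$ in $\R^3$ {\bf standard} if (\ref{eqLink}) holds. Let $b$ be the bilinear form on $\R^2$ with matrix $E$, so that $b([u],[v])=|u|_0|v|_1+|u|_1|v|_0$.

\begin{lemma}\label{lemLink}
If $A$ is admissible for $T$, then
\[
N_{A\cdot T}(\Phi_Au,\Phi_Av)-N_T(u,v)=b(A[u],A[v])-b([u],[v]).
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{thmAction} it suffices to treat one move. For the exchange both sides vanish. For the other moves write $T=T_G$, and let $x$ and $y$ range over the points of the two orbits in $(0,1)$. Only pairs on opposite sides of $0$ can be reversed. The negative points of the first orbit have images $G(x)+i$, where $1\le i\le k_G(x)$. Such a point forms a reversed pair with $y$ unless $i<G(y)-G(x)$. Since $G(y)<1$, every integer $i\ge1$ satisfying this inequality is at most $k_G(x)$. The number of these reversed pairs is thus
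\[
|u|_0|v|_1-\sum_{x,y}\big\lfloor\max(G(y)-G(x),0)\big\rfloor .
\]
Here $G(y)-G(x)$ is never an integer, because the orbits are distinct. Adding the same count with $u$ and $v$ interchanged gives
\[
N_T(u,v)=b([u],[v])-\sum_{x,y}\big\lfloor\,|G(x)-G(y)|\,\big\rfloor .
\]
By the formulas for $G'$ in Lemma~\ref{lemMove}, twists and reflections leave the last sum unchanged.
\end{proof}

\begin{theorem}\label{thmAmbient}
Let $T$ and $T'$ be transitive overlapping systems whose Lorenz attractors are standardly embedded in $\R^3$. If a homeomorphism of $\R^3$ carries one attractor onto the other, then $T$ and $T'$ have the same critical itineraries, up to the exchange. In particular they have the same entropy.
\end{theorem}

\begin{proof}
Let $H$ be the homeomorphism and $A$ the matrix of Proposition~\ref{propMatrix}, so that $T'=A\cdot T$. Let $u\in\Per(T)$ and $u'=\Phi_Au\in\Per(T')$. The loop $H\gamma_u$ avoids $W'$. By Lemma~\ref{lemEnd} and its proof, it is a finite union of arcs, on each of which the symbolic past is constant and eventually repeats $u'$. The inverse branches contract, so $\phi'_{-t}H\gamma_u$ lies in any given tubular neighborhood of $\gamma_{u'}$ once $t$ is large. (For an embedding that is not smooth, use a small neighborhood together with a retraction onto $\gamma_{u'}$ that moves points only slightly.) A small homotopy then carries this loop to a multiple $n\gamma_{u'}$. The map $\pi'$ extends continuously to a neighborhood of $\Lambda(T')$ in $\R^3$, since $L'$ is a finite complex. Comparing classes in $H_1(L')$ gives $n[u']=[u']$, so $n=1$.

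Apply this to two distinct words $u,v$. The two loops remain disjoint under the flow and under the small homotopies. Hence
\[
|\operatorname{lk}(\gamma_u,\gamma_v)|=|\operatorname{lk}(H\gamma_u,H\gamma_v)|=|\operatorname{lk}(\gamma_{u'},\gamma_{v'})|.
\]
By (\ref{eqLink}) and Lemma~\ref{lemLink}, $b(A[u],A[v])=b([u],[v])$. By statement 2 of Lemma~\ref{lemPer} this also holds when $u=v$, and by statement 3 the vectors $[u]$ span $\R^2$. So $A$ preserves $b$, which forces $A=\pm I$ or $\pm E$. Since $A$ is admissible, it is $I$ or $E$.
\end{proof}

\end{document}
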